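# Isentropic gas dynamics with vacuum for pressure laws without power-law asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and compactness of bounded entropy solutions of the one-dimensional isentropic Euler equations, for large data with vacuum, without assuming that the pressure is asymptotic to a power at the vacuum. The result covers asymptotically isothermal gases, logarithmic corrections and oscillating adiabatic exponents. The proof uses cancellation of singularities in Tartar's relation, with energy estimates in place of expansions of the entropy kernel.

## 1. Results

Consider
$$U_t+F(U)_x=0,\qquad U=(\rho,m),\quad F=(m,\ m^2/\rho+p(\rho)),\quad u=m/\rho. \tag{1.1}$$

**Previous results.** For $p=\kappa\rho^\gamma$, large-data existence with vacuum is due to DiPerna [1] for a sequence of exponents, Ding–Chen–Luo and Chen [2] for $1<\gamma\le5/3$, Lions–Perthame–Tadmor [3] for $\gamma\ge3$, and Lions–Perthame–Souganidis [4] for the remaining $\gamma>1$. Huang–Wang [5] and LeFloch–Shelukhin [6] treated the exactly isothermal law $\gamma=1$.

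For general pressures, Chen–LeFloch [7] treated laws with an expansion at the vacuum whose leading term is $\kappa\rho^\gamma$, $1<\gamma<3$. Chen–Schrecker [8] extended this method to relativistic flow. The "asymptotically isothermal" laws of [9] are isothermal at large density, not at the vacuum.

In 2026, K. Chen [10] announced existence for $C^2$ laws with $p/\rho^\gamma\to\kappa>0$, $\gamma>1$. Le Floch–LeFloch [11] constructed relativistic entropy kernels for every $\gamma>1$ under power asymptotics with an integrable remainder, and refer to companion papers for compactness. We use neither preprint.

Apart from the exactly isothermal case, all these results require $p\sim\kappa\rho^\gamma$ with $\gamma>1$. We remove this requirement.

**Hypotheses.** Throughout, $p\in C[0,\infty)\cap C^3(0,\infty)$, $p(0)=0$, and
$$p'>0,\quad \rho p''+2p'>0\quad(\rho>0),\qquad \rho|p''|+\rho^2|p'''|\le Cp'\quad(0<\rho\le1).$$
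Put $c=\sqrt{p'}$, and let $\Gamma=1+\rho p''/p'$ be the local adiabatic exponent. We assume one of the following.

- **(a)** $\limsup_{\rho\to0}\Gamma<3$.
- **(b)** $\liminf_{\rho\to0}\Gamma>1$ and $\int_0^1(c/\rho)^{1/2}\,d\rho/\rho<\infty$. This holds whenever $\liminf_{\rho\to0}\Gamma>3$.
- **(c)** $\int_0^1|\Gamma-3|\,d\rho/\rho<\infty$.

Let $k(\rho)$ be a primitive of $c/\rho$, and put $k_0=k(0+)\ge-\infty$, $w=u+k$, $z=u-k$. Fix $M\in(k_0,k(\infty))$ and the invariant region
$$K=\{U:\rho>0,\ w\le M,\ z\ge-M\}\cup\{0\}.$$
If $k(\infty)=\infty$, all data with bounded density and velocity lie in some such $K$.

A *weak entropy pair* is a $C^2$ pair $(\eta,q)$ on $K\setminus\{0\}$ with $\nabla q=\nabla\eta\,\nabla F$ and $(1+|k|)|\eta|+|q|\to0$ as $\rho\to0$. For finite $k_0$ this is the usual vanishing at the vacuum. The mechanical energy is included whenever $c$ is bounded near $0$. An *entropy solution* is a weak solution satisfying the entropy inequality, including its initial term, for every convex weak pair.

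**Theorem 1.** Let $\Omega\subset\mathbb R^2$ be open and $U_n:\Omega\to K$ measurable. Suppose $\eta(U_n)_t+q(U_n)_x$ is precompact in $H^{-1}_{\rm loc}$ for every convex weak pair. Then $(U_n)$ is precompact in $L^1_{\rm loc}$.

**Theorem 2.** For every measurable $U_0:\mathbb R\to K$, system (1.1) has a global entropy solution with values in $K$. The set of all $K$-valued entropy solutions is precompact in $L^1_{\rm loc}$.

Newly covered laws include:

- every genuinely nonlinear $p\in C^3[0,\infty)$ with $p(0)=0$ and $p'>0$ on $[0,\infty)$, such as $\rho+\rho^2$;
- laws equal to $\rho^\gamma|\log\rho|^a$ near $0$, for $\gamma>0$, $\gamma\ne3$, $a\neq0$;
- laws with no limiting exponent, such as $\Gamma=2+\frac12\sin\log\rho$ or $\Gamma=5+\sin\log\rho$.

The theorems also cover $p=\kappa\rho^\gamma(1+P)$ with $P^{(j)}=O(\rho^{\delta-j})$, $0\le j\le3$, for every $\gamma>0$ and $\delta>0$. They do not cover unbounded $\Gamma$, nor every law whose exponent approaches $3$ slowly or oscillates across it.

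**Method.** We use the key idea of [8], which goes back to [4, 7]. In Tartar's relation, the leading singularities of suitably paired entropies cancel, while genuine nonlinearity leaves a signed term. We obtain the cancellation from finite propagation speed in state space. Entropies supported in half-planes come from Serre [12]. Passing from real exponential entropies to a larger family is inspired by [5]. Section 4.3 is in the spirit of the incompatibility results of Ball–James [13].

## 2. Entropies as finite-energy waves

Put $v=1/\rho$ and $Z=\rho c$. Then
$$dk=-Z\,dv,\quad dp=Z\,dk,\quad c_k=\frac{\Gamma-1}2,\quad \beta:=\frac{Z_k}{2Z}=\frac{1+c_k}{2c}>0.$$
Since $\int^\infty Z^2dv<\infty$, monotonicity gives $Z\lesssim\sqrt\rho$, and Cauchy–Schwarz gives $\rho k^2\to0$ at the vacuum. So $K$ is compact and $F$ is continuous on it. The set $K$ is convex because $(\rho k)''>0$.

Write $\eta=\rho\varphi$ and $q=u\eta+\psi$. The entropy equations become $\psi_u=Z\varphi_k$, $\psi_k=Z\varphi_u$. In the variables $\Phi=(h,g)=(Z\varphi+\psi,\ Z\varphi-\psi)/\sqrt{2Z}$ they read
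$$h_k-h_u=\beta g,\qquad g_k+g_u=\beta h. \tag{2.1}$$
We identify a solution with its entropy pair. We have
$$\eta=\sqrt{\rho/(2c)}\,(h+g),\qquad [\Phi_1,\Phi_2]:=\eta_1q_2-\eta_2q_1=\rho(g_1h_2-h_1g_2).$$
The reflection $u\mapsto-u$, $h\leftrightarrow g$ preserves (2.1).

Only $k\le M$ matters on $K$. For $k>M$, replace $\beta$ by a nonnegative $C^1$ continuation vanishing for $k\ge M_1$. Continue $Z$ and $v$ by $Z_k=2\beta Z$ and $v_k=-1/Z$.

**Evolution in $k$.** As $k$ increases, (2.1) preserves $h,g\ge0$, and $h$ is then nondecreasing along the lines $w=\text{const}$. In either direction, Gronwall's inequality gives, for the translation-invariant norms in $u$ used below,
$$\|h(k)\|+\|g(k)\|\le e^{|\int_{k'}^k\beta|}\big(\|h(k')\|+\|g(k')\|\big),\qquad e^{\int_{k'}^k\beta}=\sqrt{Z(k)/Z(k')}. \tag{2.2}$$

**Evolution in $u$.** On $(k_0,\infty)$, let $\mathsf A:L^2(Z\,dk)\to L^2(dk/Z)$ be $\mathsf A\varphi=Z\varphi_k$, with maximal domain. Then $D(\varphi,\psi)=(-\mathsf A^*\psi,\mathsf A\varphi)$ is skew-adjoint for the norm $\|\Phi\|^2=\int(h^2+g^2)\,dk$.

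A *wave* is a solution $\Phi(u)=e^{uD}\Phi_0$ with $\Phi_0\in\operatorname{Dom}D$. By the definition of $\mathsf A^*$, we have $\varphi_1\psi_2\to0$ at $k_0$ for any two elements of the domain. In particular $\psi(k_0+)=0$. Integrate $(\varphi^2)_k$ from $\infty$ and $(\psi^2)_k$ from $k_0$. Since $Z$ is nondecreasing, this gives
$$\sup_k|\Phi|^2\le2\|\Phi\|\,\|D\Phi\|. \tag{2.3}$$
For $k\le M$, Cauchy–Schwarz gives
$$|\eta|\lesssim\sqrt\rho\,(\|\Phi\|+\|D\Phi\|),\qquad|\psi|\le\sqrt p\,\|D\Phi\|. \tag{2.4}$$
Thus waves define continuous pairs on $K$ that vanish at the vacuum. The first bound also shows that $\psi\in\operatorname{Dom}\mathsf A^*$ whenever $\psi,\psi_k\in L^2(dk/Z)$ and $\psi\sqrt v\to0$ at $k_0$.

The identity $(h^2+g^2)_u=(h^2-g^2)_k$ gives propagation speed one. We may therefore allow data that grow as $k\to\infty$, since truncating them does not change the solution on $K$ when $k_0$ is finite.

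**Lemma 2.1.** For $\kappa\ne0$ there are weak pairs $E_\kappa$, given by $(\varphi,\psi)=e^{\kappa u}(f_\kappa(k),j_\kappa(k))$, with the following properties.

1. $f_{-\kappa}=f_\kappa>0$, $j_{-\kappa}=-j_\kappa$, and $0<j_\kappa<Zf_\kappa$ for $\kappa>0$.
2. Their entropies have positive definite Hessians, and $[E_\kappa,E_{\kappa'}]>0$ for $\kappa<\kappa'$ and $\rho>0$.
3. Every wave is a uniform limit on $K$ of linear combinations of the $E_\kappa$.

*Proof.* Take $\Phi_0$ compactly supported in $k>M$, and put $(f,j)=(\kappa-D)^{-1}\Phi_0$. For $k\le M$,
$$Zf'=\kappa j,\qquad j'=\kappa Zf.$$
To get a solution that is nontrivial there, let $\Psi\ne0$ solve the ODE $(\kappa+D)\Psi=0$ and decay at infinity. Choose $\Phi_0$ not orthogonal to $\Psi$. If $(f,j)$ vanished for $k\le M$, integration by parts would contradict this choice.

For any nontrivial solution obtained in this way,
$$(fj)'=\kappa(Zf^2+j^2/Z),\qquad (Z^2f^2-j^2)'=2ZZ_kf^2.$$
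Since $fj$ and $j$ vanish at $k_0$, we get $\kappa fj>0$ and $|j|<Z|f|$. As $f$ never vanishes, the solution is unique up to a factor. This proves (1).

The Hessian of $\varphi$ in $(v,u)$ is
$$\kappa^2\begin{pmatrix}Z^2\varphi&-\psi\\-\psi&\varphi\end{pmatrix}>0,$$
so that of $\rho\varphi(1/\rho,m/\rho)$ is positive definite. For two parameters $\kappa<\tilde\kappa$,
$$(f\tilde j-\tilde fj)'=(\tilde\kappa-\kappa)(Zf\tilde f-j\tilde j/Z)>0.$$
This proves (2).

Now let $\Phi_0\in C_c^\infty(M,\infty)$. Its wave $\Phi$ vanishes on $K$. Hence on $K$, for $\kappa>0$,
$$e^{\kappa u}(\kappa-D)^{-1}\Phi_0=\int_0^\infty e^{-\kappa\tau}\Phi(k,u+\tau)\,d\tau.$$
For $\kappa<0$ the same holds with $-\int_{-\infty}^0$. By (2.4), the $E_\kappa$ are weak pairs. By uniqueness of the Laplace transform, a functional on $C(K;\mathbb R^2)$ annihilating all $E_\kappa$ annihilates all $u$-translates of these waves.

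The span of these translates is dense in $L^2$. Indeed, a solution orthogonal to it vanishes for $k>M$, and hence everywhere, by (2.2) after mollification in $u$. A dense subspace of $\operatorname{Dom}D$ invariant under the group is a core [14, Proposition II.1.7]. Now (2.4) and Hahn–Banach give (3). ∎

For a probability measure $\nu$ on $K$, write $\langle\cdot\rangle$ for its integral and $V(\Phi)=(\langle\eta\rangle,\langle q\rangle)$. Call $\nu$ a *Tartar measure* if
$$\langle[\Phi,\Psi]\rangle=V(\Phi)\wedge V(\Psi) \tag{2.5}$$
whenever $\Phi,\Psi$ are among the $E_\kappa$. Then (2.5) holds for all sums of waves and constant pairs $(\eta,q)$.

The next lemma is a version of DiPerna's vertex lemma [1].

**Lemma 2.2.** Let $\nu\ne\delta_0$ be a Tartar measure, and let $U_*$ maximize $\rho$ on $\operatorname{supp}\nu$. Then $w\le w_*$ and $z\ge z_*$ on $\operatorname{supp}\nu\setminus\{0\}$.

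*Proof.* By (2.5), $\Lambda(\kappa)=\langle q_\kappa\rangle/\langle\eta_\kappa\rangle$ is strictly increasing. For $\kappa\ge1$,
$$0<\Lambda(1)-\Lambda(-1)\le\frac{\langle2\rho f_\kappa j_\kappa\rangle}{\langle\eta_\kappa\rangle\langle\eta_{-\kappa}\rangle}\lesssim\frac{f_\kappa(k_*)^2}{\langle\eta_\kappa\rangle\langle\eta_{-\kappa}\rangle}.$$
Let $U_1\ne0$ be in the support and let $\delta>0$. Since $0<f_\kappa'<\kappa f_\kappa$, integration near $U_1$ and $U_*$ gives
$$\langle\eta_\kappa\rangle\gtrsim_\delta f_\kappa(k_*)e^{\kappa(w_1-k_*-\delta)},\qquad \langle\eta_{-\kappa}\rangle\gtrsim_\delta f_\kappa(k_*)e^{\kappa(-z_*-k_*-\delta)}.$$
Letting $\kappa\to\infty$ and then $\delta\to0$ yields $w_1\le z_*+2k_*=w_*$. Reflection gives the other inequality. ∎

## 3. Reduction in case (a)

**Proposition 3.1.** Under (a), every Tartar measure is a Dirac mass.

Let $\nu\ne\delta_0$. Fix $I=[s_1,s_2]\subset(z_*+2k_0,w_*)$ and a smooth $\mu\ge0$ supported in $I$. We shall prove
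$$\int_{\rho>0}\rho\beta\,\mu(w)\,d\nu=0. \tag{3.1}$$
This suffices. With Lemma 2.2, it gives $w=w_*$ almost everywhere off the vacuum, and by reflection $z=z_*$. So $\nu=\lambda\delta_{U_*}+(1-\lambda)\delta_0$. Then (2.5) for $E_{\pm1}$ gives $\lambda=\lambda^2$.

### Step 1. Choice of scales

Choose $\theta\in(0,1)$, $r>0$ and $k_2\in(k_0+r,M)$ such that
$$c_k\le\theta\ \text{ on }(k_0,k_2],\qquad 2k_2\le s_1-z_*-r,\qquad s_2+4r\le w_*.$$
Put $R=M-s_1$ and $B(k)=1+\int_k^\infty(\beta^2+|\beta'|)$, so that $\beta\le B$. For $k\le M$ the hypotheses give $c\gtrsim\rho^\theta$ and $\beta^2+|\beta'|\lesssim c^{-2}$. Therefore
$$1/c+B\lesssim\rho^{-\theta}\qquad(k\le M). \tag{3.2}$$

Let $\sigma=\theta/(1+\theta)$ and fix $\sigma'\in(\sigma,1/2)$. For a level $\ell\downarrow k_0$, set
$$Z_\ell=Z(\ell),\quad L=2+|\log Z_\ell|,\quad Y=\max_{\ell\le k\le k_2-r}\frac{Z(k+r)}{Z(k)},\quad N=L^3Y^{\sigma'},\quad \ell'=\ell+\frac4N.$$
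All constants in this section are independent of $\ell$, and all limits are taken as $\ell\downarrow k_0$.

For $\ell\le k\le k_2-r$ we have $v(k+r/2)\ge r/(2Z(k+r))$. Using $d\log\rho=dk/c$ and $c_k\le\theta$, we obtain
$$\Big(1+\frac{\theta r}{2c(k)}\Big)^{1/\theta}\le\frac{\rho(k+r/2)}{\rho(k)}\le\frac{2c(k)Y}r.$$
Thus $1/c\lesssim Y^\sigma$ on $[\ell,M]$. Since $Z\lesssim\sqrt\rho$, we have $\int_\ell^Mdk/c\lesssim L$, and so $B(\ell)\lesssim LY^\sigma$. Hence, for some $\delta>0$,
$$\int_\ell^\infty\beta\lesssim L,\qquad LB(\ell)\lesssim N^{1-\delta}. \tag{3.3}$$
Moreover, $\rho$ and $Z$ change by bounded factors over intervals of length $4/N$ in $[\ell,M]$.

Let $\varpi=\rho(\min(\ell+R,M))^{(1-\theta)/2}$. Iterating the definition of $Y$ gives $Z(\ell+R)\lesssim Y^CZ_\ell$. Also $Z\gtrsim\rho^{1+\theta}$. So $\varpi\lesssim(Y^CZ_\ell)^\epsilon$ for all small $\epsilon>0$. Take $\sigma'+C\epsilon<1/2$ and use $1\le Y\lesssim1/Z_\ell$. This gives
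$$N^2Z_\ell\to0,\qquad N^3Z_\ell+\varpi N\log N=o(\sqrt Y). \tag{3.4}$$

We use the characteristic coordinates $\xi=u+(k-\ell)$ and $\zeta=u-(k-\ell)$, and the translates
$$\Phi^s(k,u)=\Phi(k,u-s+\ell).$$
Evaluating $\Phi^s$ on $K$ with $s\in I$ means evaluating $\Phi$ at $\xi=w-s\le R$. If also $\zeta\ge-2/N$ there, then $k\le\ell+R$.

### Step 2. Two linear estimates

At a fixed level $k$, let $\|f\|_*=\sup_a\|f\|_{L^2(a,a+1)}$, the norm being taken in $u$.

*Below $\ell'$.* Let $\Phi$ be a wave that is smooth in $u$. In either $\|\cdot\|_*$ or the supremum norm, suppose $\|\Phi(\ell')\|+N^{-1}\|\Phi_u(\ell')\|\le H$. Then, in the same norm,
$$\|\psi(k)\|\lesssim\sqrt{Z_\ell}\,H,\qquad\|\eta(k)\|\lesssim N\sqrt{Z_\ell}\,H\qquad(k\le\ell'). \tag{3.5}$$
The first bound is (2.2), which also gives $\|\psi_u(k)\|\lesssim N\sqrt{Z_\ell}H$. For the second, integrate $\varphi_v=-\psi_u$ from $\ell'$ and use $1/c(\ell')\lesssim N$.

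*Above $\ell'$.* Call a solution on $k\ge\ell'$ *outgoing* if it equals $(0,G(u-k))$ for $k\ge M_1$. From (2.1),
$$(\partial_k-\partial_u)(h_u+\tfrac12\beta g)=\tfrac12(\beta^2h+\beta'g).$$
So an outgoing solution that is smooth in $u$ satisfies
$$(h_u+\tfrac12\beta g)(k,u)=-\tfrac12\int_k^\infty(\beta^2h+\beta'g)(k',u+k-k')\,dk', \tag{3.6}$$
$$g(k,u)=G(u-k)-\int_k^\infty(\beta h)(k',u-k+k')\,dk'. \tag{3.7}$$

### Step 3. A high-frequency wave $a$

Fix $0\le\omega\in C_c^\infty(0,1)$ with integral one. In the variables $(h,g)$, let
$$S=N^{3/2}\omega(N(k-\ell)-1)\,\omega(Nu)\,(1,0),$$
$$A^+(u)=\int_{-\infty}^ue^{(u-\tau)D}S(\tau)\,d\tau,\qquad A^-(u)=\int_u^\infty e^{(u-\tau)D}S(\tau)\,d\tau.$$
Put $A_j^\pm=(h_j^\pm,g_j^\pm)=(N^{-1}\partial_u)^jA^\pm$. Each $A_j=A_j^++A_j^-$ is a wave. The part $A_j^+$ is supported in $\zeta>-2/N$, and $A_j^-$ in $\xi<3/N$. These supports are disjoint for $k\ge\ell'$.

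Unitarity gives $\|A_j^\pm(u)\|\lesssim1$ and $\|DA_j^\pm(u)\|\lesssim N$. By (2.3), $|A_j^\pm|\lesssim\sqrt N$. Also $A_j^+$ is outgoing, with profile $G_j$ bounded in $L^2(\mathbb R)$.

Let $m_j=\sup_{k\ge\ell'}\|A_j^+(k)\|_*$. By (3.3), (3.6) and (3.7),
$$\|h_{j+1}^+(k)\|_*\lesssim B(k)m_j/N,\qquad\|g_{j+1}^+(k)-G_{j+1}(\cdot-k)\|_*\lesssim N^{-\delta}m_j.$$
Thus $m_{j+1}\lesssim1+N^{-\delta}m_j$, with $m_0\lesssim\sqrt N$. Fix an integer $n\ge1/(2\delta)$. Then $m_j\lesssim1$ for each $j\ge n$. The reflected argument applies to $A^-$. For each $j>n$ and all $k\ge\ell'$ we obtain
$$\|A_j^\pm(k)\|_*\lesssim1,\qquad\|h_j^+(k)\|_*+\|g_j^-(k)\|_*\lesssim B(k)/N. \tag{3.8}$$

Set $a=A_{n+1}$, with parts $(h^\pm,g^\pm)$. By (3.2), (3.4), (3.5) and (3.8),
$$\sup_{k\le M}\big(\|\eta_a(k)\|_*+N^{-1}\|\eta_{a_u}(k)\|_*\big)\lesssim1. \tag{3.9}$$

For each fixed $k$,
$$\|h^+_u+\tfrac12\beta g^+\|_*+\|g_u^--\tfrac12\beta h^-\|_*\to0. \tag{3.10}$$
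To see this, note that in (3.6) only $\int_k^\infty\beta'(k')G_{n+1}(u+k-2k')\,dk'$ remains to be estimated. Approximate $\beta'\mathbf 1_{(k,\infty)}$ in $L^1$ by test functions and integrate by parts, using $G_{n+1}=G_n'/N$. The integral tends to zero in $L^2$. The second term of (3.10) follows by reflection.

Next integrate $(\partial_k-\partial_u)h^-=\beta g^-+(N^{-1}\partial_u)^{n+1}S_1$ from level $\ell$. For $1/N<\xi<3/N$ the initial value is zero, so
$$h^-=\sqrt N\,(\omega*\omega^{(n+1)})(N\xi-1)+\int_\ell^k\beta g^-\,dk'\qquad(k\ge\ell').$$
On this $\xi$-interval, the last term has $L^2$ norm $O(LB(\ell)/N)=o(1)$. Here we use $|g^-|\lesssim\sqrt N$ below $\ell'$ and (3.8) above it. The first term has a fixed squared norm $c_1>0$.

Define $T(U)=\int\mu(s)[a_u^s,a^s](U)\,ds$. For $k\ge\ell'$,
$$T=\rho\sum_\pm\int\mu(w-\xi)\,(h^\pm g^\pm_u-g^\pm h^\pm_u)\,d\xi.$$
Integrate by parts so that derivatives fall only on $\mu$, $h^+$ and $g^-$. Then (3.8) gives $|T|\lesssim\rho B\lesssim1$. For fixed $U$, (3.10) gives
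$$T=\rho\beta\int\mu(w-\xi)\big((g^+)^2+(h^-)^2\big)\,d\xi+o(1).$$
For $k\le\ell'$, (3.5) gives $|T|\lesssim N^2Z_\ell\to0$. By Fatou's lemma,
$$\liminf\langle T\rangle\ge c_1\int_{\rho>0}\rho\beta\mu(w)\,d\nu. \tag{3.11}$$

### Step 4. A wave $b$ with large mean

Let $P\ge0$ solve (2.1) for $k\ge\ell$, with data $(N\omega(Nu-3),0)$ at $k=\ell$. It is supported in $\{\xi>3/N,\ \zeta<4/N\}$. Let $\tilde P=\vartheta(N(k-\ell))P$, where $\vartheta$ is smooth and rises from $0$ to $1$ on $[0,1]$.

The source $\tilde S=(\partial_u-D)\tilde P$ is supported in a box with sides $O(1/N)$, and $|\partial_u^j\tilde S|\lesssim N^{2+j}$. Put
$$Q(u)=\int_{-\infty}^ue^{(u-\tau)D}\tilde S(\tau)\,d\tau,\qquad b=\tilde P-Q.$$
Then $b$ is a wave supported in $\xi\ge3/N$, so its support does not meet that of $A_j^-$. The part $Q$ is outgoing and supported in $\{\zeta>0,\ u>0\}$. By (2.3), $|Q|+N^{-1}|Q_u|\lesssim N$. By (2.2), the same bound holds for $P$ at level $\ell'$.

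**Lower bound.** We claim that
$$\langle\eta_{b^s}\rangle\gtrsim\sqrt Y\qquad(s\in I). \tag{3.12}$$
On $K$ we have $|\eta_{Q^s}|\lesssim\varpi N=o(\sqrt Y)$ and $\eta_{\tilde P^s}\ge0$. It is therefore enough to bound $P^s$ from below near $U_*$.

Let $k_1$ attain the maximum defining $Y$. For $k\ge k_1$, $P$ dominates the solution with data $(N\omega(N\xi-3),0)$ at level $k_1$. At level $k_1+r$, the $h$-component of that solution is supported in $0<\xi<3r$. Integrating (2.1) in $u$ shows that its integral is $\cosh(\frac12\log Y)\ge\sqrt Y/2$. By monotonicity of $h$, this profile in $\xi$ is a lower bound for $h_P$ at all levels $k\ge k_2$.

Suppose $|w-w_*|<r$ and $|z-z_*|<r$. The line of constant $z$ leading up to this state crosses $s<w'<s+3r$ at levels in $[k_2,M]$, where $\beta\gtrsim1$. Integrating the equation for $g$ along it gives $g_{P^s}\gtrsim\sqrt Y$. These states have positive $\nu$-measure, which proves (3.12).

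**Upper bound.** We claim that
$$|g_b|\lesssim N,\quad|h_b|\lesssim\rho^{-\theta}\log N\qquad(\ell'\le k\le M,\ \zeta\ge-2/N,\ \xi\le R). \tag{3.13}$$

For $P$, only the strip $-2/N\le\zeta\le4/N$ matters. Let $\bar g$ be the supremum of $g_P$ on this strip, over $k\ge\ell$. It is finite because $\beta=0$ for large $k$. Integration across the strip gives
$$h_P\le N\omega(N\xi-3)+\frac3N B\big(\max(\ell,k-3/N)\big)\,\bar g.$$
Integration along the strip then gives $\bar g\lesssim B(\ell)+N^{-\delta}\bar g$, so $\bar g\lesssim N$. The term containing $\omega$ vanishes on the strip for $k\ge\ell'$. Hence $h_P\lesssim\rho^{-\theta}$ there.

For $Q$, consider its outgoing primitive $\bar Q=\int_{-\infty}^uQ$. For $0\le t\le R$, the operator $\int_0^te^{\tau D}d\tau$ has spectral multiplier $O((1+|D|)^{-1})$. Let $\Pi_\lambda$ be the dyadic spectral projections on $\lambda\le1+|D|<2\lambda$. By (2.3) and duality, $\Pi_\lambda$ maps $L^2\to L^\infty$ and $L^1\to L^2$ with norms $O(\sqrt\lambda)$. Since $\|\tilde S\|_{L^1_uL^1_k}\lesssim1$ and $\|\tilde S\|_{L^1_uL^2_k}\lesssim\sqrt N$,
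$$|\bar Q|\lesssim\sum_{\lambda\le N}1+\sum_{\lambda>N}(N/\lambda)^{1/2}\lesssim\log N\qquad(u\le R).$$
Applying (3.6) to $\bar Q$ gives $|h_Q|\lesssim B(k)\log N$. This proves (3.13).

### Step 5. Cancellation

Let $j\in\{n+1,n+2\}$. Above $\ell'$, only $A_j^+$ meets $b$, and on $K$ it does so only for $k\le\ell+R$. In the bracket, the large component of each wave multiplies the small component of the other. Use (3.8) and (3.13) there, and use (3.5) below $\ell'$. We obtain
$$\sup_{U\in K}\big\|[A_j^s,b^s](U)\big\|_{L^2(I,ds)}\lesssim\varpi\log N+N^2Z_\ell=o(\sqrt Y/N). \tag{3.14}$$
Relation (2.5) implies the three-term identity
$$\langle\eta_{b^s}\rangle\langle[a_u^s,a^s]\rangle=\langle\eta_{a^s}\rangle\langle[a_u^s,b^s]\rangle-\langle\eta_{a_u^s}\rangle\langle[a^s,b^s]\rangle.$$
Divide by $\langle\eta_{b^s}\rangle$ and integrate against $\mu$. By Cauchy–Schwarz, (3.9), (3.12) and (3.14), we get $\langle T\rangle\to0$. With (3.11), this proves (3.1) and Proposition 3.1. ∎

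## 4. Reduction in cases (b) and (c)

In case (c), $\Gamma\to3$ because $\rho\Gamma'$ is bounded. So in both cases $c_k$ lies between positive constants near the vacuum, and $k_0$ is finite. Normalize $k_0=0$. For $0<k\le M$,
$$c\asymp k,\quad\beta\lesssim1/k,\quad Z(2k)\lesssim Z(k),\quad\rho\asymp Z/k,\quad p\le kZ,\quad Z\gtrsim k^2.$$
In case (b), $\sum_j2^{-j}Z(2^{-j})^{-1/2}<\infty$. In case (c), $Z\asymp k^2$. We choose the continuation of $Z$ large enough that $v>0$ on $(0,2M]$.

Let $\nu\ne\delta_0$ be a Tartar measure. The vectors $V(E_{\pm1})$ are independent, and the components $h,g$ of $E_{\pm1}$ are bounded on $K$. So (2.5) gives, for every wave,
$$|V(\Phi)|\lesssim\sup|\Phi|. \tag{4.1}$$

### 4.1 Two families with almost complementary supports

The functions $r_\pm=\varphi\pm\psi/Z$ satisfy
$$(\partial_k\mp\partial_u)r_\pm=\beta(r_\mp-r_\pm).$$
They and their $u$-derivatives therefore obey the maximum principle as $k$ increases.

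Given $\phi\in C_c^\infty(\mathbb R)$, prescribe $r_\pm=\phi$ at level $\ell$. The entropy equations give $r_\pm-\phi=O(k)$ uniformly in $\ell$. By the maximum principle, these solutions converge as $\ell\to0$. The limit $\chi[\phi]$ is a wave, since $\psi=O(kZ)$. It is linear in $\phi$, satisfies $\int r_\pm\,du=\int\phi$, and vanishes unless $[z,w]$ meets $\operatorname{supp}\phi$. If $\phi\ge0$, then $h,g\ge0$, and so $|q|\lesssim\eta$ on $K$.

We need the following positivity property.

**(Pos)** If $z_1<\tau<w_1$, then $h,g\gtrsim\int\phi$ near the state $(w_1,z_1)$, uniformly for $\phi\ge0$ supported sufficiently near $\tau$.

Indeed, at a small fixed level $r$, the component $h$ has integral $\sqrt{Z(r)/2}\int\phi$ and is supported in $|w-\tau|\le3r$. Use the monotonicity of $h$ and integrate the equation for $g$, as in the proof of (3.12). Reflection gives the bound for $h$.

With $\omega$ as before, set
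$$b_\epsilon(\tau)=\chi\big[\epsilon^{-1}\omega((\tau-\cdot)/\epsilon)\big],\qquad X_\epsilon(\tau)=V(b_\epsilon(\tau)).$$
Then $b_\epsilon(\tau)$ is supported in $\{w>\tau-\epsilon,\ z<\tau\}$, and $\int|X_\epsilon|\,d\tau\lesssim1$. By (Pos), $|X_\epsilon|\gtrsim1$ on compact subintervals of $(z_*,w_*)$ for small $\epsilon$.

Let $\Theta_\epsilon$ be the wave with data $(\varphi,\psi)=(\min(v,v(\epsilon)),0)$ at $u=0$. The constant pair $(\eta,q)=(1,s)$ corresponds to $(\varphi,\psi)=(v,s-u)$. Define
$$a_\epsilon(s)=(v,s-u)-\Theta_\epsilon(k,u-s),\qquad\alpha_\epsilon(s)=V(a_\epsilon(s)).$$
By finite propagation, $a_\epsilon(s)=0$ on $\{w\ge s+\epsilon,\ z\le s-\epsilon\}$.

For fixed $R>1$, the difference $\Delta=\Theta_\epsilon-\Theta_{R\epsilon}$ satisfies $\|\Delta\|^2\lesssim\epsilon^3/Z(\epsilon)$ and $\|D\Delta\|^2\lesssim\epsilon/Z(\epsilon)$. By (2.3),
$$|\Theta_\epsilon-\Theta_{R\epsilon}|\lesssim_R\epsilon/\sqrt{Z(\epsilon)}. \tag{4.2}$$

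**Lemma 4.1.** Along a sequence $\epsilon\to0$, the functions $\alpha_\epsilon$ converge boundedly and pointwise on $[-M,M]$ to some $\alpha$. Every interval in $[-M,M]$ contains a subinterval $J$ on which one of the following holds:

- $\alpha=0$ almost everywhere;
- there is a fixed vector $\alpha_0\ne0$ with $|\alpha_\epsilon-\alpha_0|\le|\alpha_0|/2$ for all small $\epsilon$.

*Proof.* In case (b), (4.1) and (4.2) give uniform convergence of the continuous functions $\alpha_\epsilon$ along dyadic $\epsilon$. This suffices.

In case (c), let $y=c/\rho$. Then $\tilde\beta=y_k/(2y)\in L^1(0,2M)$. By Hardy's inequality, the entropy $\eta$ of $\Theta_\epsilon$ is the finite-energy solution of
$$(y\eta_k)_k=y\eta_{uu},\qquad\eta|_{k=0}=0,\qquad(\eta,\eta_u)|_{u=0}=\big(\min(1,\rho/\rho(\epsilon)),0\big).$$
The functions $\sqrt y(\eta_u\pm\eta_k)$ solve (2.1) with coefficient $\tilde\beta$. They have opposite values at $k=0$, and their initial data are bounded in $L^1$ uniformly in $\epsilon$.

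Write this system as integral equations along reflected characteristics. Use either the supremum norm with weight $e^{-\lambda u}$, or the norm $\sup_k\int_0^{2M-k}e^{-\lambda u}|\cdot|\,du$. In both, the integral operator has norm at most
$$C\sup_k\int_0^{2M} e^{-\lambda|k-k'|}|\tilde\beta(k')|\,dk'.$$
This is less than $1/2$ for large $\lambda$. Iteration therefore produces the finite-energy solution, and bounds $\int_0^{2M-k}(|\eta_u|+|\eta_k|)\,du$ uniformly in $k$ and $\epsilon$.

Since $\eta$ is even in $u$ and $\psi_u=c\eta_k-\eta$, the functions $\alpha_\epsilon$ are bounded in $BV$. Pass to a sequence along which they converge pointwise and the measures $|\alpha_\epsilon'|$ converge weakly. Unless $\alpha=0$ almost everywhere on the given interval, choose a point where $\alpha\ne0$ and the limit measure has no atom. A small neighborhood of that point serves as $J$. ∎

**Lemma 4.2 (cancellation).** For $\iota\in\{0,1\}$,
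$$\int_{-M}^M|\alpha_\epsilon(s)\wedge X_\epsilon(s-\iota\epsilon)|\,ds=o(\epsilon),\qquad\int\langle\eta_{b_\epsilon(\tau)}\mathbf 1_{w\le\tau}\rangle\,d\tau\to0.$$

*Proof.* Translate so that $s=0$. Write $a=a_\epsilon(0)$ and $b=b_\epsilon(\tau)$, where $|\tau|\le\epsilon$. Their supports meet only in the strips $|w|\le2\epsilon$ and $|z|\le2\epsilon$.

Fix a large $R$. On the strips, for $k\le R\epsilon$,
$$|a|\lesssim\epsilon/\sqrt{Z(k)},\qquad|b|\lesssim\sqrt{Z(k)}/\epsilon.$$
The second bound is the maximum principle. The first follows from (4.2), because $\Theta_{3R\epsilon}$ equals $(\varphi,\psi)=(v(3R\epsilon),0)$ there.

Now consider $|w|\le2\epsilon$ and $k\ge R\epsilon$. Each of $a,b$ vanishes on one side of this strip. For either solution, let $\bar h$ be the supremum of $|h|$ on the strip over $k\ge(R-2)\epsilon$. It is finite because $\beta=0$ for large $k$. Integration across the strip gives $|g|\le C(\epsilon/k)\bar h$. Integration along it then shows that $h$ changes by at most $C\bar h/R$, with $C$ independent of $R$. For large $R$ we absorb this term and obtain
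$$|h_a|+\frac k\epsilon|g_a|\lesssim\frac\epsilon{\sqrt{Z(\epsilon)}},\qquad|h_b|+\frac k\epsilon|g_b|\lesssim\frac{\sqrt{Z(\epsilon)}}\epsilon.$$
The other strip is symmetric.

Thus $|[a,b]|\lesssim\rho\min(1,\epsilon/k)$ on the strips. By (2.5), the first integral is $O(\epsilon\langle\rho\min(1,\epsilon/k)\rangle)=o(\epsilon)$. The same bounds give $\epsilon\eta_b\lesssim\sqrt{\rho(\epsilon)}$ on the strips, which proves the second assertion. ∎

### 4.2 The support has a gap

**Lemma 4.3.** There is an open interval $J\Subset(z_*,w_*)$ such that $w,z\notin J$ on $\operatorname{supp}\nu\setminus\{0\}$.

*Proof.* We show that every subinterval of $(z_*,w_*)$ contains an interval avoided by $w$. Applying the reflected statement inside that interval then proves the lemma.

Choose $J\Subset(z_*,w_*)$ from Lemma 4.1. In its second alternative, Lemma 4.2 and $|X_\epsilon|\gtrsim1$ give
$$\alpha_\epsilon(s+\epsilon)\wedge\alpha_\epsilon(s)=o(\epsilon)\quad\text{in }L^1_{\rm loc}(J).$$
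So the difference quotients of $\arg\alpha_\epsilon$ tend to zero in $L^1_{\rm loc}(J)$. Hence $\alpha$ has constant direction almost everywhere on $J$.

Pass to a subsequence along which the integrands in Lemma 4.2 tend to zero almost everywhere. By Fatou's lemma, $\liminf|X_\epsilon(\tau)|<\infty$ almost everywhere. In either alternative, almost every $\tau\in J$ therefore has a sequence $\epsilon\to0$ such that
$$X_\epsilon(\tau)\to X,\qquad\alpha\wedge X=0\ \text{ a.e. on }J,\qquad\langle\eta_{b_\epsilon(\tau)}\mathbf 1_{w\le\tau}\rangle\to0. \tag{4.3}$$

Take $0\le\phi\in C_c^\infty(J)$. Let $W$ solve (2.1) and equal $(\phi(w),0)$ for $k\ge M_1$. Integration toward smaller $k$ shows that
$$h_W\ge\phi(w),\qquad g_W\le0,$$
and that $W=0$ for $w>\sup\operatorname{supp}\phi$.

By (2.2), $Z\varphi_W$, $\psi_W$ and all their $u$-derivatives are bounded. So $\psi_W$ has a smooth, compactly supported trace $\psi_0$ at $k=0$, which vanishes to the right of $J$. The entropy equations give successively
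$$\varphi_W=O(v),\qquad\psi_W-\psi_0=O(k^2),\qquad(\varphi_W+\psi_0'v)_k=O(k^2/Z)=O(1),$$
and the same bounds hold for $u$-derivatives. Also $Zv^2\lesssim1$.

Consequently, in the variables $(\varphi,\psi)$, the function $\tilde W=W-(-\psi_0'v,\psi_0)$ takes values in $\operatorname{Dom}D$, up to truncation at large $k$. It vanishes for large $u$ and satisfies
$$(\partial_u-D)\tilde W=\psi_0''(u)\,(v,0).$$
Let $W_\tau$ be the sum of the wave $e^{(u-\tau)D}\tilde W(\tau)$ and the constant pair $\int_\tau^\infty\psi_0''(s)(v,s-u)\,ds$. It has the same data as $W$ at $u=\tau$, so it equals $W$ on $\{z<\tau<w\}$. Duhamel's formula gives
$$\int_\tau^\infty\psi_0''(s)a_\epsilon(s)\,ds-W_\tau=\int_\tau^\infty\psi_0''(s)e^{(u-s)D}\big((v-v(\epsilon))_+,0\big)\,ds.$$
After one integration by parts in $s$, the graph norm of the right side is seen to be $O(\|(v-v(\epsilon))_+\|_{L^2(Z\,dk)})=o(1)$. Hence
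$$V(W_\tau)=\int_\tau^\infty\psi_0''\alpha\,ds.$$

By (2.5) and (4.3), $\langle[W_\tau,b_\epsilon(\tau)]\rangle\to0$. The contribution from $w\le\tau$ tends to zero by (4.3), since $W_\tau$ is a bounded pair. On $\{z<\tau<w\}$, the bracket is at most $-\rho\phi(w)g_{b_\epsilon(\tau)}\le0$. By (Pos), no support point has both $z<\tau<w$ and $\phi(w)>0$. This holds for almost every $\tau\in J$ and every $\phi$, so $w$ avoids $J$. ∎

### 4.3 Oscillations cannot cross a gap

Here we use the space-time structure as well as (2.5).

**Lemma 4.4.** Let $(\eta_i,q_i)$, $i\in\{b,d,e\}$, be bounded divergence-free fields on $\mathbb R^2_{t,x}$ such that
$$|q_i|\le C\eta_i,\qquad[b,e]\ge\eta_b/C,\qquad[d,b]\ge\eta_b/C,\qquad|[d,e]|\le C\eta_b. \tag{4.4}$$
Then either $\eta_b=0$ almost everywhere, or its mean over the unit disc is at least a constant $\gamma_1(C)>0$.

*Proof.* Take Lipschitz potentials with $(\partial_x,-\partial_t)\mathcal P_i=(\eta_i,q_i)$. Since $|q_i|\le C\eta_i$, each nonempty level set has the form $\{x_-(t)\le x\le x_+(t)\}$, with each of $x_\pm$ either $C$-Lipschitz or infinite. Through each of its points passes an entire $C$-Lipschitz graph contained in it.

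For almost every value in the range of $\mathcal P_b$, the level set is a single graph. By Fubini's theorem and the one-dimensional area formula, we may also assume that at almost every point of this graph all three potentials are differentiable, (4.4) holds, and $\eta_b>0$. Along such a graph,
$$\frac{d\mathcal P_e}{dt}=-\frac{[b,e]}{\eta_b}\le-\frac1C,\qquad\frac{d\mathcal P_d}{dt}=\frac{[d,b]}{\eta_b}\ge\frac1C.$$
Call a $C$-Lipschitz graph *good* if it has these two monotonicity properties. Locally uniform limits of good graphs are good.

Let $x=x_0(t)$ be good, and let $t_0-r<t_1<t_0<t_2<t_0+r$. A level graph of $\mathcal P_e$ through $(t_1,x_0(t_1))$ lies to the right of $x_0$ after time $t_1$. A level graph of $\mathcal P_d$ through $(t_2,x_0(t_2))$ lies to its right before time $t_2$. The two graphs therefore meet in
$$\Omega_r=\{|t-t_0|<r,\ 0<x-x_0(t)<4Cr\}.$$
So $(\mathcal P_d,\mathcal P_e)(\Omega_r)$ contains a rectangle of area $r^2/C^2$. By the area formula,
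$$r^2/C^2\le\int_{\Omega_r}|[d,e]|\le C\int_{\Omega_r}\eta_b. \tag{4.5}$$
The same holds on the left of the graph.

Suppose $\mathcal P_b$ is nonconstant. A level set with interior would have a finite boundary graph, which is a limit of good graphs. Then (4.5) would fail on its inner side. So every level set is a good graph. Apply (4.5) to the one through the origin, with a small fixed $r$. ∎

**Proposition 4.5.** Assume (b) or (c). Let $U_n$, defined on the disc $B_4$, generate the constant Young measure $\nu$. Suppose its entropy productions tend to zero in $H^{-1}_{\rm loc}$ for all $E_\kappa$. Then $\nu$ is a Dirac mass.

*Proof.* By Lemma 2.1, the productions tend to zero for all waves. By the div-curl lemma [15], $\nu$ is a Tartar measure. Assume $\nu\ne\delta_0$, and let $J=(s-\delta,s+\delta)$ be the gap from Lemma 4.3. Put
$$\mathcal G=K\setminus\{\rho>0,\ w\in J\text{ or }z\in J\},\qquad\mathcal Q=\{U\in K\setminus\{0\}:z\le s-\delta,\ w\ge s+\delta\}.$$
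The set $\mathcal G$ is compact, and $\mathcal Q$ is open and closed in it. Since $U_*\in\mathcal Q$, we have $\nu(\mathcal Q)>0$. Projecting $U_n$ onto $\mathcal G$ changes each pair by $o(1)$ in $L^2$. So we may assume $U_n\in\mathcal G$.

*Three entropies.* Let $b=\chi[\phi]$, where $0\ne\phi\ge0$ is supported in $J$. It vanishes on $\mathcal G\setminus\mathcal Q$. By (Pos) and compactness, $h_b,g_b\gtrsim1$ on $\mathcal Q$.

Let $e=\chi[\vartheta(\tau)\exp(\kappa\tau)]$, where $0\le\vartheta\le1$ is a test function supported in $(s-\delta,\infty)$ and equal to one on $[s,M]$. Normalize $f_\kappa(0)=1$. By the maximum principle, the functions $r_\pm$ of $e$ and of $E_\kappa$ differ by at most $\exp(\kappa s)$ on $K$.

For $E_\kappa$ with $\kappa>0$, the ratio $\varrho=g/h\in(0,1)$ satisfies
$$\varrho'=\beta(1-\varrho^2)-2\kappa\varrho,\qquad f_\kappa'/f_\kappa=\kappa(1-\varrho)/(1+\varrho).$$
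As $\kappa\to\infty$, it follows that $\varrho\to0$ locally uniformly in $k>0$, and that $\varphi=\exp(\kappa(w+o(1)))$. Hence $g_e/h_e\to0$ uniformly on $\mathcal Q$. For large $\kappa$, therefore, $[b,e]>0$ on $\mathcal Q$.

Construct $d$ by reflection, so that $[d,b]>0$ on $\mathcal Q$. At each point of $\mathcal G\setminus\mathcal Q$, one of $d,e$ vanishes. Thus (4.4) holds on all of $\mathcal G$ for some $C$.

*The measure is carried by $\mathcal Q$.* Suppose $\nu(\mathcal Q)<1$, and fix $0<\gamma_0<\min(\gamma_1,\langle\eta_b\rangle)$. On $B_3$, write the three entropy productions as $\operatorname{div}R_n$, with $R_n\to0$ in $L^2$.

The sets $\{\eta_b(U_n)=0\}\cap B_1$ have measure bounded below. By the weak $(1,1)$ maximal inequality, they contain Lebesgue points $y_n$ of $\eta_b(U_n)$ at which the maximal function of $|R_n|^2\mathbf 1_{B_3}$ tends to zero.

For each fixed small $r$, the mean of $\eta_b(U_n)$ on $B_r(y_n)$ tends to $\langle\eta_b\rangle$. For fixed $n$, it tends to zero as $r\to0$. So there are radii $r_n\to0$ at which it equals $\gamma_0$.

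Rescale about $y_n$ by $r_n$. The rescaled $R_n$ tend to zero in $L^2_{\rm loc}(\mathbb R^2)$. By the div-curl lemma, weak limits of the three rescaled fields satisfy the hypotheses of Lemma 4.4. But the limit $\eta_b$ has mean $\gamma_0$ over the unit disc, a contradiction. Hence $\nu(\mathcal Q)=1$.

*Conclusion.* Modify the increasing function $Z(\rho)$, only where $k<\delta/2$, so that it is linear near $\rho=0$. This defines a pressure satisfying (a), with the same entropy equations for $k>\delta/2$.

Take any of its exponential pairs. Cut off the data of this pair on $u=s$ outside a neighborhood of $[\delta,2M]$. This gives a wave for the original pressure, which agrees with the pair on $\mathcal Q$ by finite propagation. So $\nu$ is a Tartar measure for the modified pressure, and Proposition 3.1 applies. ∎

## 5. Proofs of the theorems

**Proof of Theorem 1.** Let $\nu_y$, $y\in\Omega$, be the Young measure of a subsequence. The span of the $E_\kappa$ is separable in $C(K;\mathbb R^2)$. So the div-curl lemma shows that almost every $\nu_y$ is a Tartar measure. In case (a), apply Proposition 3.1.

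In cases (b) and (c), let $y$ be a common Lebesgue point of the functions $\langle\nu_\cdot,f\rangle$, for a countable dense set of $f\in C(K)$. For fixed small $r$, the productions of $U_n(y+r\,\cdot)$ converge strongly in $H^{-1}(B_4)$ to the divergences of the rescaled weak limits. As $r\to0$, those weak limits converge in $L^2$ to constants. A diagonal sequence therefore satisfies the hypotheses of Proposition 4.5 with $\nu=\nu_y$.

In all cases $\nu_y$ is a Dirac mass almost everywhere, so the subsequence converges strongly. ∎

**Proof of Theorem 2.** We use Murat's lemma [15]. It states that a sequence bounded in $W^{-1,\infty}_{\rm loc}$ is precompact in $H^{-1}_{\rm loc}$ if it is the sum of an $H^{-1}_{\rm loc}$-precompact sequence and a locally bounded sequence of measures.

For entropy solutions, the productions of convex weak pairs are nonpositive, and hence are locally bounded measures. So the compactness assertion follows from Theorem 1.

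For existence we use Lu's flux modification [16]:
$$U_t+(F-\delta G)(U)_x=\varepsilon U_{xx},\qquad G=\Big(u,\ \frac{u^2}2+\int_1^\rho\frac{p'(r)}r\,dr\Big).$$
Since $\nabla G=(\nabla F-u\,\mathrm{Id})/\rho$, the Riemann invariants and entropies of (1.1) are also those of the modified system. At $\rho=\delta$, its flux Jacobian is $u\,\mathrm{Id}$. The compact convex set $K_\delta=K\cap\{\rho\ge\delta\}$ thus has boundary normals that are left eigenvectors. By [17], it is invariant.

Move $U_0$ by $O(\delta)$ toward a fixed nonvacuum state of $K$, and mollify. This gives data in $K_\delta$ converging to $U_0$ in $L^1_{\rm loc}$, and global classical solutions $U^\delta$ with values in $K_\delta$.

For a weak pair, the modified entropy flux is $q-\delta q_G$, where
$$q_G=v\psi+\Xi,\qquad d\Xi=\varphi\,du-\psi\,dv.$$
Integrate $d\Xi$ first along $u=0$ and then at constant $v$. The definition of a weak pair gives $\Xi=o(v)$ at the vacuum. So $\rho q_G\to0$ there, and $\delta q_G\to0$ uniformly on $K_\delta$. Likewise $\delta G\to0$ uniformly on $K_\delta$. The entropy identity is
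$$\eta_t+q_x=(\delta q_G+\varepsilon\eta_x)_x-\varepsilon\nabla^2\eta(U_x,U_x). \tag{5.1}$$
For convex $\eta$ and $\varepsilon\le1$, testing (5.1) with a cutoff bounds the last term in $L^1_{\rm loc}$, uniformly in $\delta$ and $\varepsilon$.

The entropy of $E_1$ is uniformly convex on $K_\delta$. Hence $\varepsilon\iint_{\mathcal C}|U_x|^2\le C(\mathcal C)C(\delta)$ on each compact set $\mathcal C$. Choose $\varepsilon=\varepsilon(\delta)\le\delta$ so small that
$$\varepsilon C(\delta)\sup_{K_\delta}|\nabla\eta_\kappa|^2\le\delta\qquad(0<|\kappa|\le1/\delta),$$
with the normalization $f_\kappa(M)=1$. Then $\varepsilon\,\partial_x\eta_\kappa(U^\delta)\to0$ in $L^2_{\rm loc}$ for every $\kappa$.

By (5.1) and Murat's lemma, the productions of all the $E_\kappa$ are precompact in $H^{-1}_{\rm loc}$. These are the only pairs used in the proof of Theorem 1, so a subsequence of $U^\delta$ converges almost everywhere. Pass to the limit in the weak form of the equation and in (5.1), with test functions that reach $t=0$. The limit is the required entropy solution. ∎
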